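\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\m}{\mathsf{m}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sfC}{\mathsf{C}}
\newcommand{\sfB}{\mathsf{B}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Monge's problem in infinite dimensions]{Transport maps, convex costs and Monge's problem in infinite dimensions}
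\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we solve Monge's transport problem on an arbitrary separable Banach space for marginals which are absolutely continuous with respect to a common log-concave, or merely $\kappa$-concave, measure. We show that every lower semicontinuous convex cost $c(y-x)$ admits an invertible optimal transport map. No smoothness or strict convexity of the cost is needed, and no bounds on moments or entropy. This covers, for all exponents $p\in[1,\infty]$, the classical Wiener space with its uniform norm. It is an infinite dimensional counterpart of the theorem of Champion--De Pascale (\emph{Duke Math. J.} 2011) and generalizes Cavalletti's result for the Cameron--Martin norm (\emph{Calc. Var. PDE} 2012).

For a Gaussian background measure the map is, whatever the cost, a shift along the Cameron--Martin space which satisfies Talagrand's inequality. Finally we show that, in contrast to finite dimensions, absolute continuity of the target cannot be dropped, not even for the Cameron--Martin norm.
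\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given probability measures $\mu_0$ and $\mu_1$ on a normed space $X$, Monge's problem asks whether the minimum of
\[
\pi\mapsto\int\|y-x\|\,d\pi(x,y)
\]
over all couplings of $\mu_0$ and $\mu_1$ is attained by a coupling of the form $(\id\times T)_*\mu_0$. For $X=\R^n$ and absolutely continuous marginals a positive answer was announced by Sudakov \cite{Sud}, but his proof had a gap. Complete proofs under various assumptions on the norm are due to Evans--Gangbo \cite{EG}, Caffarelli--Feldman--McCann \cite{CFM}, Trudinger--Wang \cite{TW}, Ambrosio--Kirchheim--Pratelli \cite{AKP} and Caravenna \cite{Car}. Arbitrary norms were reached by Champion--De Pascale \cite{CDP}, see also Bianchini--Daneri \cite{BD} and, for convex costs, Bardelloni--Bianchini \cite{BB}.

The proofs for arbitrary norms use either the Lebesgue density theorem or a decomposition of the Lebesgue measure along convex pieces of the space. Both tools break down in infinite dimensions. The density theorem can fail for Gaussian measures on Hilbert spaces \cite{Pre}, and a Gaussian measure can have delta measures as its conditional measures on transport rays (see Section \ref{sec:examples}).

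Accordingly, the infinite dimensional results concern particular costs. Ambrosio--Gigli--Savar\'e \cite[Section 6.2]{AGS} treat powers $p>1$ of a Hilbert norm. On Wiener space, Feyel--\"Ust\"unel \cite{FU} solved the problem for the squared Cameron--Martin norm, and Cavalletti \cite{Cav} solved it for that norm itself when both marginals are absolutely continuous. Nolot studied Sobolev-type norms on Wiener space \cite{Nol1} and those Gaussian measures on Hilbert spaces for which the density theorem holds \cite{Nol2}. All of these costs come from strictly convex norms. For the uniform norm, i.e. the norm of the classical Wiener space itself, \cite{Nol1} obtains convexity of the entropy but no transport map. To the best of our knowledge, Monge's problem for this norm has remained open for every exponent.

Our approach comes from the theory of metric measure spaces. Building on Gigli \cite{Gig} and Cavalletti--Huesmann \cite{CH}, Kell \cite{Kell} obtains transport maps from a comparison of volumes. If an optimal coupling splits the mass of a compact set $A$, one chooses absolutely continuous interpolations for each of the two branches. Essential non-branching makes them mutually singular. For small times each of them occupies a volume of almost $\m(A)$ inside a small neighborhood of $A$, and there is no room for both. This argument uses neither density points nor rays.

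It does not apply to a general Banach space as it stands, since optimal couplings for a norm like the uniform one do branch, and many of them are not induced by maps. We show that both of its ingredients hold for a suitable subclass of optimal couplings. We call an optimal coupling \emph{selected} if it minimizes, among all optimal couplings, the integral of
\[
b_*(x,y)=\sum_{i\ge1}2^{-i}\big(\arctan\ell_i(x)-\arctan\ell_i(y)\big)^2,
\]
where the functionals $\ell_i\in X^*$ separate points. The proof has three parts:
\begin{itemize}[label=--]
\item along the linear interpolation of a selected coupling, distinct segments do not meet at a given intermediate time (Proposition \ref{prop:nb})
\item between compactly supported measures with bounded densities, some selected coupling has absolutely continuous interpolations, with a bound that does not involve the dimension (Theorem \ref{thm:interpolation})
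\item each branch of a selected coupling can be exchanged for such a coupling, so that the comparison of volumes applies (Theorem \ref{thm:main}).
\end{itemize}
The secondary cost $b_*$ is bounded, which is why no moment conditions appear. It is not a function of $y-x$, but the second part only needs that its mixed Hessian is symmetric and negative semi-definite.

Secondary variational problems are a standard device in this context, see \cite{AKP,CDP}. Magnabosco \cite{Mag} proved convexity of the entropy along couplings chosen in such a way for crystalline norms on $\R^n$, in connection with Schultz's very strict $\mathsf{CD}$-condition \cite{Sch}. Convexity of the entropy was obtained from finite dimensional projections in \cite[Section 9.4]{AGS} and \cite{Nol1}.

The main result reads as follows. The class of $\kappa$-concave measures (Definition \ref{def:concave}) contains all log-concave measures and hence all Gaussian ones.

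\begin{thm*}[see Theorem \ref{thm:main} and Corollary \ref{cor:monge}]
Let $X$ be a separable Banach space, $\m$ a $\kappa$-concave probability measure on $X$ with $\kappa\in(-\infty,0)$, and $c:X\to[0,\infty]$ convex and lower semicontinuous. Then for all probability measures $\mu_0,\mu_1\ll\m$ there is an invertible transport map $T$ from $\mu_0$ to $\mu_1$ with
\[
\int c(T(x)-x)\,d\mu_0(x)=\min_{\pi\in\Pi(\mu_0,\mu_1)}\int c(y-x)\,d\pi(x,y).
\]
If the minimum is finite and $c$ is strictly convex on $\{c<\infty\}$, then the optimal coupling is unique.
\end{thm*}

For Gaussian measures the map has a regularity which the cost itself need not see.

\begin{cor*}[see Corollaries \ref{cor:norms} and \ref{cor:gauss}]
Let $\gamma$ be the Wiener measure on $C([0,1])$ and $p\in[1,\infty]$. Between any two probability measures $\mu_0,\mu_1\ll\gamma$ the $p$-Wasserstein distance of the uniform norm is attained by an invertible transport map $T$ such that $T(x)-x$ lies in the Cameron--Martin space $H$ for $\mu_0$-almost all $x$. If $\mu_0=\gamma$ and $\mu_1=\rho\gamma$, then
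\[
\int|T(x)-x|_H^2\,d\gamma(x)\le2\int\rho\log\rho\,d\gamma.
\]
\end{cor*}

In $\R^n$ it suffices that $\mu_0$ is absolutely continuous, and the same is true for the squared Cameron--Martin norm as long as the cost is finite \cite{FU}. One might therefore expect the assumption on $\mu_1$ to be technical, at least in Cavalletti's theorem. This is not the case.

\begin{thm*}[see Theorem \ref{thm:CM}]
Let $\gamma$ be a centered Gaussian measure with infinite dimensional Cameron--Martin space $H$. There are probability measures $\mu_0\ll\gamma$ and $\mu_1$ such that the cost $|y-x|_H$ has a unique optimal coupling, and this coupling has finite cost and is not induced by a transport map.
\end{thm*}

Section \ref{sec:examples}, which does not depend on the existence proof, also shows that $\m$ cannot be an arbitrary product of smooth positive densities.

\section{Preliminaries}

Throughout, $(X,\|\cdot\|)$ is a separable Banach space and $\cP(X)$ is the set of Borel probability measures on $X$. For $t\in[0,1]$ put
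\[
e_t:X\times X\to X,\qquad e_t(x,y)=(1-t)x+ty.
\]
The set $\Pi(\mu_0,\mu_1)$ of all $\pi\in\cP(X\times X)$ with $(e_0)_*\pi=\mu_0$ and $(e_1)_*\pi=\mu_1$ is weakly compact. A \emph{transport map} from $\mu_0$ to $\mu_1$ is a Borel map $T$ with $T_*\mu_0=\mu_1$. It \emph{induces} the coupling $(\id\times T)_*\mu_0$, and it is \emph{invertible} if it is injective on a Borel set of full $\mu_0$-measure. We use freely that injective Borel maps between Borel subsets of Polish spaces send Borel sets to Borel sets.

\subsection*{Convex costs and selected couplings}

A \emph{convex cost} is a convex, lower semicontinuous function $c:X\to[0,\infty]$. We fix a sequence $\ell_i\in X^*$ separating the points of $X$ and set
\[
a_i=\arctan\circ\,\ell_i,\qquad b_*(x,y)=\sum_{i\ge1}2^{-i}\big(a_i(x)-a_i(y)\big)^2 .
\]
The function $b_*$ is symmetric, bounded and continuous.

\begin{defn}[selected coupling]
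A pair $(c,b)$ is \emph{admissible} if $c$ is a convex cost and one of the following holds:
\begin{itemize}[label=--]
\item $b=b_*$
\item $b=0$ and $c$ is strictly convex on $\{c<\infty\}$.
\end{itemize}
For such a pair write
\[
\sfC(\pi)=\int c(y-x)\,d\pi(x,y),\qquad \sfB(\pi)=\int b\,d\pi .
\]
A coupling $\pi$ is \emph{optimal} if it minimizes $\sfC$ among the couplings with the same marginals. It is \emph{selected} if it is optimal, $\sfC(\pi)<\infty$, and it minimizes $\sfB$ among the optimal couplings with the same marginals. We say that $(\mu_0,\mu_1)$ has \emph{finite cost} if $\sfC$ is finite somewhere on $\Pi(\mu_0,\mu_1)$.
\end{defn}

Unless stated otherwise, an admissible pair $(c,b)$ is fixed.

\begin{lem}\label{lem:restriction}
\begin{enumerate}[label=(\roman*)]
\item If $(\mu_0,\mu_1)$ has finite cost, then the selected couplings form a non-empty convex subset of $\Pi(\mu_0,\mu_1)$.
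\item Let $\pi$ be selected and $\lambda\pi'\le\pi$ for some $\pi'\in\cP(X\times X)$ and $\lambda>0$. Then $\pi'$ is selected. If $\pi''$ is selected and has the same marginals as $\pi'$, then $\pi-\lambda\pi'+\lambda\pi''$ is selected as well.
\end{enumerate}
\end{lem}

\begin{proof}
Both functionals are affine, $\sfC$ is weakly lower semicontinuous and $\sfB$ is weakly continuous. This gives (i). For (ii) note that $\sfC(\pi')<\infty$. Replacing $\lambda\pi'$ by $\lambda\pi''$, where $\pi''$ is any coupling with the marginals of $\pi'$, keeps the marginals of $\pi$. It changes $\sfC$ by $\lambda(\sfC(\pi'')-\sfC(\pi'))$ and $\sfB$ by $\lambda(\sfB(\pi'')-\sfB(\pi'))$. Both claims follow.
\end{proof}

\subsection*{Splitting of couplings}

We need a variant of the Selection Dichotomy in \cite[Section 2]{Kell}, which goes back to \cite{Gig}. For $\m(A)>0$ write $\m_A=\m(A)^{-1}\m|_A$.

\begin{lem}[Splitting Lemma]\label{lem:split}
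Let $\m,\mu_0,\mu_1\in\cP(X)$ with $\mu_0,\mu_1\ll\m$, and assume $\pi\in\Pi(\mu_0,\mu_1)$ is not induced by a transport map. Then there are a compact set $A$ with $\m(A)>0$, disjoint compact sets $K_1,K_2$, a number $\lambda>0$ and $\pi^1,\pi^2\in\cP(X\times X)$ such that
\[
\lambda(\pi^1+\pi^2)\le\pi,\qquad (e_0)_*\pi^i=\m_A,
\]
and $(e_1)_*\pi^i$ is supported in $K_i$ and has bounded density with respect to $\m$.
\end{lem}

\begin{proof}
Write $\mu_0=\rho_0\m$ and $\mu_1=\rho_1\m$, and disintegrate $\pi=\int\delta_x\otimes\nu_x\,d\mu_0(x)$. For a set of $x$ of positive $\mu_0$-measure, $\nu_x$ is not a delta measure. By separability there are disjoint open sets $O_1,O_2$ with $\nu_x(O_1)\nu_x(O_2)>0$ on a set of positive $\mu_0$-measure.

Up to a $\mu_1$-null set, which is $\nu_x$-null for $\mu_0$-almost all $x$, each $O_i$ is an increasing union of compact sets on which $\rho_1$ is bounded. Hence there are two such compact sets $K_i\subset O_i$, a number $\delta>0$ and a compact set $A$ with $\mu_0(A)>0$ such that
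\[
\rho_0(x)\nu_x(K_i)\ge\delta\qquad\text{for }x\in A,\ i=1,2.
\]
Put $\lambda=\delta\,\m(A)$ and
\[
\pi^i=\int\delta_x\otimes\frac{\nu_x|_{K_i}}{\nu_x(K_i)}\,d\m_A(x).
\]
Then $\lambda\pi^i\le\pi|_{A\times K_i}$. In particular $\lambda(e_1)_*\pi^i\le\mu_1|_{K_i}$, and all claims follow.
\end{proof}

\subsection*{Concave measures and entropies}

\begin{defn}[$\kappa$-concave measure]\label{def:concave}
Let $\kappa\in(-\infty,0)$. A measure $\m\in\cP(X)$ is \emph{$\kappa$-concave} if
\[
\m\big((1-t)A_0+tA_1\big)\ge\big((1-t)\m(A_0)^\kappa+t\,\m(A_1)^\kappa\big)^{1/\kappa}
\]
for all $t\in(0,1)$ and all compact sets $A_0,A_1$ of positive measure. It is \emph{log-concave} if this holds with $\m(A_0)^{1-t}\m(A_1)^t$ on the right-hand side.
\end{defn}

Log-concave measures are $\kappa$-concave for every $\kappa<0$. We use the following results of Borell \cite{Bor1,Bor2}. Gaussian measures are log-concave. The image of a $\kappa$-concave measure under a continuous linear map is $\kappa$-concave. If $\m$ is $\kappa$-concave on $\R^N$ and the affine hull $E$ of its support has dimension $d\ge1$, then $\m$ has a density
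\begin{equation}\label{eq:borell}
W^{-(d+1/|\kappa|)},\qquad W:E\to(0,\infty]\ \text{convex},
\end{equation}
with respect to the Lebesgue measure of $E$.

The \emph{Cameron--Martin norm} of a centered Gaussian measure $\gamma$ on $X$ is given by
\begin{equation}\label{eq:CM}
\frac12|v|_H^2=\sup_{\ell\in X^*}\Big(\ell(v)-\frac12\int\ell^2\,d\gamma\Big)\in[0,\infty],
\end{equation}
and $H=\{|\cdot|_H<\infty\}$ is a Hilbert space which is continuously embedded in $X$, see \cite[Chapter 2]{Bog}.

We treat two settings at the same time:
\begin{itemize}
\item[(K)] $\m$ is $\kappa$-concave, $r=-\kappa>0$, $U(s)=s^{1+r}$ and $Q=0$;
\item[(G)] $\m$ is a centered Gaussian measure, $U(s)=s\log s$ and $Q=\frac12|\cdot|_H^2$.
\end{itemize}
Only (K) is needed for the existence of transport maps. In both settings let
\[
\cU(\mu\,|\,\m)=\int U(\rho)\,d\m\quad\text{if }\mu=\rho\m,\qquad \cU(\mu\,|\,\m)=\infty\quad\text{if }\mu\not\ll\m .
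\]

\begin{lem}\label{lem:entropy}
The functional $\cU(\cdot\,|\,\m)$ is weakly lower semicontinuous. If $P_n:X\to\R^{N_n}$ are Borel maps whose $\sigma$-algebras increase and together generate the Borel $\sigma$-algebra, then
\[
\cU\big((P_n)_*\mu\,|\,(P_n)_*\m\big)\nearrow\cU(\mu\,|\,\m).
\]
\end{lem}

\begin{proof}
The first claim is standard for convex superlinear $U$, see \cite[Section 9.4]{AGS}. By Jensen's inequality the sequence is non-decreasing and bounded by $\cU(\mu\,|\,\m)$. If its limit is finite, then the densities of $\mu$ on the $\sigma$-algebras of the $P_n$ form a uniformly integrable martingale under $\m$. This martingale converges almost everywhere and in $L^1(\m)$ to a density of $\mu$, and Fatou's lemma gives the reverse inequality.
\end{proof}

\section{Non-branching of selected couplings}

In this section we show that selected couplings have the property which in \cite{Kell} is provided by essential non-branching. The background measure plays no role here. As in Rajala--Sturm \cite{RS} and \cite[Appendix]{Kell}, we recombine the trajectories passing through a common point.

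\begin{prop}\label{prop:nb}
Let $\pi$ be selected and $t\in(0,1)$. Then $e_t$ is injective on a Borel set of full $\pi$-measure. In particular, if $\pi^1,\pi^2\ll\pi$ are mutually singular, then so are $(e_t)_*\pi^1$ and $(e_t)_*\pi^2$.
\end{prop}

\begin{proof}
Let $\pi=\int\pi_z\,d\mu_t(z)$ be the disintegration over $e_t$, where $\mu_t=(e_t)_*\pi$, and put
\[
\sigma=\int\pi_z\otimes\pi_z\,d\mu_t(z).
\]
Denote the variables of $\sigma$ by $(x,y,x',y')$ and set $v=y-x$, $v'=y'-x'$. Under $\sigma$ the pairs $(x,y)$ and $(x',y')$ have law $\pi$. The pairs $(x,y')$ and $(x',y)$ have a common law $\hat\pi$, whose marginals are those of $\pi$. Since $e_t(x,y)=e_t(x',y')$ holds $\sigma$-almost everywhere, so do the identities
\begin{equation}\label{eq:cross}
y'-x=tv+(1-t)v',\qquad x-x'=-t(v-v'),\qquad y-y'=(1-t)(v-v').
\end{equation}
The first identity and convexity of $c$ give
\[
\sfC(\hat\pi)\le\int\big(t\,c(v)+(1-t)c(v')\big)\,d\sigma=\sfC(\pi)<\infty .
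\]
Thus $\hat\pi$ is optimal and equality holds.

We claim that $v=v'$ holds $\sigma$-almost everywhere. If $c$ is strictly convex on $\{c<\infty\}$, this follows from the equality just obtained. Otherwise $b=b_*$, and since $\pi$ is selected,
\begin{align*}
0\ge2\big(\sfB(\pi)-\sfB(\hat\pi)\big)&=\int\big(b(x,y)+b(x',y')-b(x,y')-b(x',y)\big)\,d\sigma\\
&=-2\sum_{i\ge1}2^{-i}\int\big(a_i(x)-a_i(x')\big)\big(a_i(y)-a_i(y')\big)\,d\sigma .
\end{align*}
By \eqref{eq:cross} the product in the last integral is non-positive, and it is negative wherever $\ell_i(v-v')\ne0$. Hence $\ell_i(v-v')=0$ almost everywhere for all $i$, which proves the claim.

By \eqref{eq:cross} again, $(x,y)=(x',y')$ holds $\sigma$-almost everywhere. So there is a Borel map $S:X\to X\times X$ with $\pi_z=\delta_{S(z)}$ for $\mu_t$-almost all $z$. The Borel set $\{S\circ e_t=\id\}$ has full $\pi$-measure, and $e_t$ is injective on it.
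\end{proof}

\section{Existence of absolutely continuous interpolations}

In this section we find one selected coupling whose interpolations are spread out. At this stage we do not know that every selected coupling has this property, and the proof of the main theorem will not require it.

\begin{defn}[interpolation inequality]
Assume (K) or (G). A coupling $\pi$ satisfies the \emph{interpolation inequality} if for all $t\in(0,1)$ the measures $\mu_t=(e_t)_*\pi$ satisfy
\begin{equation}\label{eq:II}
\cU(\mu_t\,|\,\m)+t(1-t)\int Q(y-x)\,d\pi\le(1-t)\,\cU(\mu_0\,|\,\m)+t\,\cU(\mu_1\,|\,\m).
\end{equation}
\end{defn}

The finite dimensional input is the following version of McCann's displacement convexity \cite{McC}. Its proof is given in the appendix.

\begin{lem}\label{lem:finite}
Assume (K) or (G) with $X=\R^N$. Let $k:\R^N\times\R^N\to\R$ be a smooth function such that the matrix $-D_{xy}k=(-\partial_{x_i}\partial_{y_j}k)_{i,j}$ is everywhere symmetric and positive definite. Let $\mu_0,\mu_1\in\cP(\R^N)$ have compact support and bounded densities with respect to $\m$. Then every minimizer of $\pi\mapsto\int k\,d\pi$ in $\Pi(\mu_0,\mu_1)$ satisfies the interpolation inequality.
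\end{lem}

Neither $k$ nor $N$ appears in \eqref{eq:II}. We may therefore let the cost degenerate and the dimension grow at the same time.

\begin{thm}\label{thm:interpolation}
Assume (K) or (G). Let $\mu_0,\mu_1\in\cP(X)$ have compact support and bounded densities with respect to $\m$, and assume $(\mu_0,\mu_1)$ has finite cost. Then some selected coupling in $\Pi(\mu_0,\mu_1)$ satisfies the interpolation inequality. In particular, its interpolations are absolutely continuous with respect to $\m$.
\end{thm}

\begin{proof}
Denote the right-hand side of \eqref{eq:II} by $u_t$, and note that it is finite. The proof has two steps.

\textsc{Step 1}: \emph{For every $\epsilon>0$ some minimizer $\pi^\epsilon$ of $\sfC+\epsilon\sfB$ in $\Pi(\mu_0,\mu_1)$ satisfies the interpolation inequality.}

The function $c$ is the supremum of its continuous affine minorants. As $X$ is separable, countably many of them suffice, say
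\[
c=\sup_{i\ge1}(\ell_i'-\alpha_i),\qquad \ell_i'\in X^*,\ \alpha_i\in\R .
\]
In the setting (G) the supremum in \eqref{eq:CM} may likewise be restricted to a sequence $\ell_i''$, and we put $\beta_i=\frac12\int(\ell_i'')^2d\m$. In the setting (K) put $\ell_i''=0$ and $\beta_i=0$. Define
\[
P_n=(\ell_i,\ell_i',\ell_i'')_{i\le n}:X\to\R^{3n},\qquad \m_n=(P_n)_*\m,
\]
and
\[
c_n=\max_{i\le n}(\ell_i'-\alpha_i)^+,\qquad Q_n=\max_{i\le n}(\ell_i''-\beta_i)^+ .
\]
Let $b_n$ be the $n$-th partial sum of $b_*$ if $b=b_*$, and $b_n=0$ if $b=0$. The continuous functions $c_n$, $Q_n$, $b_n$ increase to $c$, $Q$, $b$. Lemma \ref{lem:entropy} applies to the maps $P_n$, because the $\ell_i$ separate points.

We have $c_n=\bar c_n\circ P_n$ with $\bar c_n$ convex and Lipschitz on $\R^{3n}$. Mollifying $\bar c_n$ and adding a small multiple of the squared Euclidean norm gives a smooth function $\tilde c_n$ with positive definite Hessian such that
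\[
|\tilde c_n-\bar c_n|\le\frac1n\qquad\text{on the compact set }P_n(\supp\mu_1-\supp\mu_0).
\]
Similarly $b_n=\bar b_n\circ(P_n\times P_n)$, where $\bar b_n$ is either zero or
\[
\bar b_n(\xi,\eta)=\sum_{i\le n}2^{-i}(\arctan\xi_i-\arctan\eta_i)^2 .
\]
Here $\xi_i$ and $\eta_i$ are the coordinates corresponding to $\ell_i$. The matrix $-D_{\xi\eta}\bar b_n$ is diagonal with non-negative entries. Hence for
\[
k_n(\xi,\eta)=\tilde c_n(\eta-\xi)+\epsilon\,\bar b_n(\xi,\eta)
\]
the matrix $-D_{\xi\eta}k_n=D^2\tilde c_n-\epsilon D_{\xi\eta}\bar b_n$ is symmetric and positive definite.

The measure $\m_n$ is again $\kappa$-concave, respectively centered Gaussian. The measures $(P_n)_*\mu_0$ and $(P_n)_*\mu_1$ have compact support and bounded densities with respect to $\m_n$. So Lemma \ref{lem:finite} applies to a coupling $\bar\pi_n$ of these two measures which minimizes the integral of $k_n$. Let $\mu_0^\xi$ and $\mu_1^\eta$ be the disintegrations of $\mu_0$ and $\mu_1$ over $P_n$, and lift $\bar\pi_n$ to
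\[
\pi_n=\int\mu_0^\xi\otimes\mu_1^\eta\,d\bar\pi_n(\xi,\eta)\in\Pi(\mu_0,\mu_1).
\]
Then $(P_n\times P_n)_*\pi_n=\bar\pi_n$. Let $\pi^\epsilon$ be the weak limit of a subsequence of $(\pi_n)$.

For $j\le n$ and every $\pi'\in\Pi(\mu_0,\mu_1)$, comparing $\bar\pi_n$ with $(P_n\times P_n)_*\pi'$ gives
\[
\int\big(c_j(y-x)+\epsilon b_j\big)\,d\pi_n\le\int k_n\,d\bar\pi_n+\frac1n\le\sfC(\pi')+\epsilon\sfB(\pi')+\frac2n .
\]
All $\pi_n$ are supported in one compact set. Letting first $n\to\infty$ and then $j\to\infty$ shows that $\pi^\epsilon$ minimizes $\sfC+\epsilon\sfB$.

It remains to verify \eqref{eq:II}. Since $P_n$ is linear, $(P_n)_*(e_t)_*\pi_n=(e_t)_*\bar\pi_n$. In the setting (G), formula \eqref{eq:CM} for $\m_n$ shows that half the squared Cameron--Martin norm of $P_nv$ is at least $Q_n(v)$. Thus Lemmas \ref{lem:finite} and \ref{lem:entropy} yield, for $j\le n$,
\[
\cU\big((P_j)_*(e_t)_*\pi_n\,|\,\m_j\big)+t(1-t)\int Q_j(y-x)\,d\pi_n\le u_t .
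\]
By lower semicontinuity the same holds with $\pi^\epsilon$ in place of $\pi_n$. Now let $j\to\infty$ and use Lemma \ref{lem:entropy} and monotone convergence.

\textsc{Step 2}: \emph{Every weak limit point $\pi$ of $\pi^\epsilon$ as $\epsilon\to0$ is selected and satisfies the interpolation inequality.}

Let $\pi'\in\Pi(\mu_0,\mu_1)$ be selected. Then $\sfC(\pi')\le\sfC(\pi^\epsilon)$ and
\[
\sfC(\pi^\epsilon)+\epsilon\sfB(\pi^\epsilon)\le\sfC(\pi')+\epsilon\sfB(\pi')<\infty .
\]
Hence $\sfB(\pi^\epsilon)\le\sfB(\pi')$ and $\sfC(\pi^\epsilon)\le\sfC(\pi')+\epsilon\sfB(\pi')$. In the limit $\sfC(\pi)\le\sfC(\pi')$ and $\sfB(\pi)\le\sfB(\pi')$, so $\pi$ is selected. Finally, the left-hand side of \eqref{eq:II} is weakly lower semicontinuous in the coupling, and the right-hand side depends only on the marginals.
\end{proof}

\section{Existence of transport maps}

We now combine the two previous sections with the comparison of volumes of \cite{CH,Kell}. That an interpolation inequality with negative dimension parameter, as in (K), is enough for this comparison was observed in \cite[Section 5]{Kell}.

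\subsection*{Solution of Monge's problem}

\begin{thm}\label{thm:main}
Let $\m\in\cP(X)$ be $\kappa$-concave for some $\kappa\in(-\infty,0)$, and let $(c,b)$ be admissible. Assume $\mu_0,\mu_1\in\cP(X)$ are absolutely continuous with respect to $\m$ and $(\mu_0,\mu_1)$ has finite cost. Then there is exactly one selected coupling in $\Pi(\mu_0,\mu_1)$, and it is induced by an invertible transport map.
\end{thm}

In the next two corollaries $\m$ is as in the theorem, and $\mu_0,\mu_1\ll\m$ are arbitrary probability measures.

\begin{cor}\label{cor:monge}
For every convex cost $c$ some optimal coupling of $\mu_0$ and $\mu_1$ is induced by an invertible transport map. If $(\mu_0,\mu_1)$ has finite cost and $c$ is strictly convex on $\{c<\infty\}$, then there is no other optimal coupling.
\end{cor}

\begin{cor}\label{cor:norms}
\begin{enumerate}[label=(\roman*)]
\item Let $D\subset X$ be closed and convex. If some coupling of $\mu_0$ and $\mu_1$ is concentrated on $\{y-x\in D\}$, then there is an invertible transport map $T$ with $T(x)-x\in D$ for $\mu_0$-almost all $x$.
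\item For every $p\in[1,\infty]$ the value
\[
W_p(\mu_0,\mu_1)=\inf_{\pi\in\Pi(\mu_0,\mu_1)}\big\|\,\|y-x\|\,\big\|_{L^p(\pi)}
\]
is attained by an invertible transport map.
\end{enumerate}
\end{cor}

\begin{proof}[Proof of the theorem]
We work in the setting (K). Selected couplings exist by Lemma \ref{lem:restriction}. Suppose that one of them, $\pi$, is not induced by a transport map, and let $A$, $K_i$, $\lambda$ and $\pi^i$ be given by the Splitting Lemma.

By Lemma \ref{lem:restriction} each $\pi^i$ is selected. So its marginals $\m_A$ and $\mu_1^i=(e_1)_*\pi^i$ satisfy the assumptions of Theorem \ref{thm:interpolation}. Let $\tilde\pi^i\in\Pi(\m_A,\mu_1^i)$ be a selected coupling satisfying the interpolation inequality, and write
\[
(e_t)_*\tilde\pi^i=\rho_t^i\m,\qquad A_t^i=\{\rho_t^i>0\},\qquad t\in(0,1).
\]
We make three observations on the sets $A_t^i$.

First, two applications of Lemma \ref{lem:restriction} show that
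\[
\tilde\pi=\pi-\lambda(\pi^1+\pi^2)+\lambda(\tilde\pi^1+\tilde\pi^2)
\]
is selected. The measures $\tilde\pi^1,\tilde\pi^2\ll\tilde\pi$ are concentrated on the disjoint sets $A\times K_1$ and $A\times K_2$. Thus Proposition \ref{prop:nb} gives
\[
\m(A_t^1\cap A_t^2)=0 .
\]

Second, $\cU(\m_A\,|\,\m)=\m(A)^{-r}$ and $\cU(\mu_1^i\,|\,\m)<\infty$. By H\"older's inequality and \eqref{eq:II},
\[
1\le\m(A_t^i)^r\int(\rho_t^i)^{1+r}\,d\m\le\m(A_t^i)^r\Big((1-t)\,\m(A)^{-r}+t\,\cU(\mu_1^i\,|\,\m)\Big).
\]
Hence
\[
\liminf_{t\to0}\m(A_t^i)\ge\m(A).
\]

Third, let $R$ be the diameter of $A\cup K_1\cup K_2$. Up to an $\m$-null set, $A_t^i$ is contained in $A^{tR}=\{z\,|\,\operatorname{dist}(z,A)\le tR\}$. As $t\to0$ these neighborhoods decrease to the closed set $A$.

Together these observations give
\[
\m(A)=\lim_{t\to0}\m(A^{tR})\ge\liminf_{t\to0}\big(\m(A_t^1)+\m(A_t^2)\big)\ge2\m(A),
\]
which contradicts $\m(A)>0$. So every selected coupling in $\Pi(\mu_0,\mu_1)$ is induced by a transport map.

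The average of two selected couplings is selected, and it is induced by a map only if the two maps agree $\mu_0$-almost everywhere. This proves uniqueness. Finally, exchanging the two factors of $X\times X$ turns the selected coupling $(\id\times T)_*\mu_0$ into a selected coupling for the admissible pair $(c(-\,\cdot),b)$. The latter is induced by a map $S$, so that $S(T(x))=x$ for $\mu_0$-almost all $x$.
\end{proof}

\begin{proof}[Proof of the corollaries]
If the cost is finite, apply the theorem to $(c,b_*)$. If it is infinite, every coupling is optimal and we apply the theorem to $(0,b_*)$. For the uniqueness statement apply it to $(c,0)$. This proves Corollary \ref{cor:monge}.

For Corollary \ref{cor:norms}(i) let $c$ vanish on $D$ and be infinite elsewhere. For (ii) and $p<\infty$ take $c=\|\cdot\|^p$. If $p=\infty$, the infimum is attained by a coupling because $\Pi(\mu_0,\mu_1)$ is weakly compact and balls are closed. Now apply (i) to $D=\{\|\cdot\|\le W_\infty(\mu_0,\mu_1)\}$.
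\end{proof}

\begin{rem*}
(1) The map depends only on $(c,b)$ and the marginals. The measure $\m$ enters the proof but not the selection.

(2) The Cameron--Martin norm is a convex cost, so Corollary \ref{cor:monge} contains the existence result of \cite{Cav}.
\end{rem*}

\subsection*{Density bounds and Cameron--Martin shifts}

Once the selected coupling is known to be unique, the interpolation inequality holds for its restrictions and can be localized. In the following $T$ is the map of Theorem \ref{thm:main}, and
\[
T_t=(1-t)\id+tT,\qquad \mu_t=(T_t)_*\mu_0 .
\]
All maps constructed for Corollaries \ref{cor:monge} and \ref{cor:norms} are of this kind.

\begin{prop}\label{prop:density}
For every $t\in(0,1)$ the measure $\mu_t$ is absolutely continuous with respect to $\m$. Writing $\mu_s=\rho_s\m$ and $r=-\kappa$, for $\mu_0$-almost all $x$ we have
\[
\rho_t(T_t(x))^r\le(1-t)\rho_0(x)^r+t\rho_1(T(x))^r .
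\]
If $\m$ is a centered Gaussian measure, then for $\mu_0$-almost all $x$
\begin{equation}\label{eq:pointwise}
\log\rho_t(T_t(x))+\frac{t(1-t)}2|T(x)-x|_H^2\le(1-t)\log\rho_0(x)+t\log\rho_1(T(x)).
\end{equation}
\end{prop}

The inequality in the next corollary is the one found by Talagrand \cite{Tal} for the quadratic cost. Here it holds for a map which is optimal for an arbitrary convex cost.

\begin{cor}\label{cor:gauss}
If $\m=\gamma$ is a centered Gaussian measure, then $T(x)-x\in H$ for $\mu_0$-almost all $x$. If in addition $\mu_0=\gamma$, then
\[
\int|T(x)-x|_H^2\,d\gamma(x)\le2\int\rho_1\log\rho_1\,d\gamma .
\]
\end{cor}

\begin{proof}[Proof of the proposition]
Fix $t$. By Theorem \ref{thm:main} and Proposition \ref{prop:nb}, both $T$ and $T_t$ are injective on a Borel set $\Omega$ of full $\mu_0$-measure. By Lusin's theorem, $\mu_0$-almost all of $\Omega$ is covered by countably many compact subsets of $\Omega$ on each of which $T$ is continuous and the functions $\log\rho_0$ and $\log\rho_1\circ T$ are bounded.

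Let $A$ be a compact subset of one of these sets with $\mu_0(A)>0$, and put
\[
\pi^A=\mu_0(A)^{-1}(\id\times T)_*(\mu_0|_A).
\]
By injectivity,
\[
(e_s)_*\pi^A=\mu_0(A)^{-1}\mu_s|_{T_s(A)}\qquad\text{for }s\in\{0,t,1\}.
\]
So the marginals of $\pi^A$ have compact support and bounded densities. By Lemma \ref{lem:restriction} and Theorem \ref{thm:main}, $\pi^A$ is the only selected coupling between them. Hence it satisfies the interpolation inequality by Theorem \ref{thm:interpolation}. In particular $\mu_t|_{T_t(A)}\ll\m$, and it follows that $\mu_t\ll\m$.

After cancelling the normalization, \eqref{eq:II} in the setting (K) reads
\[
\int_A\rho_t(T_t)^r\,d\mu_0\le\int_A\big((1-t)\rho_0^r+t\rho_1(T)^r\big)\,d\mu_0 .
\]
In the setting (G) it reads as \eqref{eq:pointwise} integrated over $A$ against $\mu_0$. Here the negative part of $\log\rho_t(T_t)$ is $\mu_0$-integrable because $s\log s$ is bounded below. As $A$ is arbitrary, both pointwise inequalities follow.
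\end{proof}

\begin{proof}[Proof of the corollary]
The three logarithms in \eqref{eq:pointwise} are finite $\mu_0$-almost everywhere, hence so is $|T(x)-x|_H$. If $\rho_0=1$, integrate \eqref{eq:pointwise} and use $\int\rho_t\log\rho_t\,d\gamma\ge0$. Then divide by $t$ and let $t\to0$.
\end{proof}

\section{Non-existence of transport maps}\label{sec:examples}

In this section we show that neither the assumption on $\mu_1$ nor the concavity of $\m$ can be omitted. Two simple examples come from translations. For $h\in X$ let $\mu^h$ denote the image of $\mu$ under $x\mapsto x+h$.

\begin{lem}\label{lem:lines}
Assume the norm of $X$ is strictly convex and $h\ne0$. Let $\mu_0\in\cP(X)$ have finite first moment and be concentrated on a Borel set $S$ which meets every line parallel to $h$ at most once. Then no optimal coupling of $\mu_0$ and $\mu_1=\frac12(\mu_0^h+\mu_0^{2h})$ for the cost $\|y-x\|$ is induced by a transport map.
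\end{lem}

\begin{proof}
Choose $\ell\in X^*$ of norm one with $\ell(h)=\|h\|$. Every coupling $\pi$ satisfies
\[
\int\|y-x\|\,d\pi\ge\int\ell(y-x)\,d\pi=\frac32\|h\| .
\]
Equality holds for $\pi_0=\int\delta_x\otimes\frac12(\delta_{x+h}+\delta_{x+2h})\,d\mu_0(x)$. By strict convexity, every optimal coupling is therefore concentrated on pairs with $x\in S$ and $y-x\in\R h$. For such pairs $x$ is a Borel function of $y$, so there is only one optimal coupling. It is $\pi_0$, which is not induced by a map.
\end{proof}

\begin{example*}[singular target]
Let the norm be strictly convex, $\gamma$ a centered Gaussian measure and $h\in X\setminus H$. By \eqref{eq:CM} there are $\lambda_n\in X^*$ with $\lambda_n(h)=1$ and $\int\lambda_n^2\,d\gamma\le2^{-n}$. The lemma applies to $\mu_0=\gamma$ and $S=\{x\,|\,\lambda_n(x)\to0\}$.
\end{example*}

\begin{example*}[product of smooth densities]
Let $Z_i$ be uniform on $\{1,\dots,2^i\}$ and $G_i$ standard Gaussian, all independent, and put $\xi_i=Z_i+2^{-i}G_i$. The law $\m$ of $(4^{-i}\xi_i)_{i\ge1}$ on the Hilbert space of square summable sequences is a product of smooth positive densities and has finite first moment. The laws of $\xi_i$ and $\xi_i+1$ are equivalent, and their total variation distances are summable in $i$. By Kakutani's theorem, $\m^h$ is equivalent to $\m$ for $h=(4^{-i})_{i\ge1}$. The set
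\[
S=\{x\,|\,0\le4x_1<1,\ \operatorname{dist}(4^ix_i,\mathbb{Z})\to0\}
\]
has positive measure and meets every line parallel to $h$ at most once. So the lemma applies to $\mu_0=\m_S$, although $\mu_0,\mu_1\ll\m$.
\end{example*}

In the first example the mass is moved in a direction along which $\gamma$ is not quasi-invariant. The last theorem shows that staying inside the Cameron--Martin space does not help. It rests on a family of disjoint segments each of which meets a set of positive measure in just one point, as in the Nikodym-type example of \cite{AKP}. In contrast to that example, the segments here are transport rays of a distance function.

\begin{thm}\label{thm:CM}
Let $\gamma$ be a centered Gaussian measure on $X$ with $\dim H=\infty$. There are $\mu_0,\mu_1\in\cP(X)$, where $\mu_0$ has bounded density with respect to $\gamma$, such that the cost $|y-x|_H$ has a unique optimal coupling. This coupling is concentrated on $\{|y-x|_H\le1\}$ and is not induced by a transport map.
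\end{thm}

\begin{proof}
Choose $\xi_0,\xi_1,\ldots\in X^*$ orthonormal in $L^2(\gamma)$. They are independent standard Gaussian variables, and there are orthonormal vectors $h_j\in H$ with $\xi_j(k)=\langle h_j,k\rangle_H$ for $k\in H$. Define continuous maps $g:X\to\R$ and $\mathsf{n}:X\to H$ by
\[
g(x)=\xi_0(x)-\sum_{j\ge1}4^{-j}\cos\big(2^j\xi_j(x)\big),\qquad
\mathsf{n}(x)=h_0+\sum_{j\ge1}2^{-j}\sin\big(2^j\xi_j(x)\big)h_j .
\]
Then $1\le|\mathsf{n}|_H\le2$, and by Taylor's formula
\begin{equation}\label{eq:taylor}
\big|g(x+k)-g(x)-\langle\mathsf{n}(x),k\rangle_H\big|\le\tfrac12|k|_H^2\qquad\text{for }k\in H .
\end{equation}
Let $u(x)=\inf\{|x-z|_H\,|\,g(z)\le0\}$. It satisfies $u(y)\le u(x)+|y-x|_H$.

\textsc{Step 1}: \emph{The rays.} Let $g(p)=0$ and $\lambda\in(0,1)$. If $k\in H$ and $g(p+k)\le0$, then $\langle\mathsf{n}(p),k\rangle_H\le\frac12|k|_H^2$ by \eqref{eq:taylor}. Hence
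\[
|\lambda\mathsf{n}(p)-k|_H^2\ge\lambda^2|\mathsf{n}(p)|_H^2+(1-\lambda)|k|_H^2 .
\]
So $p$ is the unique point of $\{g\le0\}$ which is nearest to $x=p+\lambda\mathsf{n}(p)$, and $u(x)=\lambda|\mathsf{n}(p)|_H$. In particular, the continuous map $(p,\lambda)\mapsto p+\lambda\mathsf{n}(p)$ is injective on $\{g=0\}\times(0,1)$. Its image $\Omega$ is thus a Borel set, on which $p=p(x)$, $\lambda=\lambda(x)$ and $u$ are Borel functions.

Let $A=\{0<g<\frac14\}$ and $x\in A$. Moving along $h_0$ shows $u(x)<\frac14$. The function $k\mapsto g(x+k)$ is weakly continuous on $H$, because its series converges uniformly. Hence $x$ has a nearest point $p$ in $\{g\le0\}$, and $g(p)=0$. The Lagrange multiplier rule gives $x-p=\lambda\mathsf{n}(p)$ with $0<\lambda\le u(x)$. Thus $A\subset\Omega$ and $\lambda<\frac14$ on $A$. Since $\xi_0$ is independent of the other $\xi_j$, we have $\gamma(A)>0$. Put $\mu_0=\gamma_A$.

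\textsc{Step 2}: \emph{Each ray contains at most one typical point.} The angles $\theta_j=2^j\xi_j(x)$ are independent under $\gamma$, and for every integer $n\neq0$ the mean of $e^{\mathrm{i}n\theta_j}$ tends to zero as $j\to\infty$. By the strong law of large numbers and Weyl's criterion, $(\theta_j)_{j\ge1}$ is equidistributed modulo $2\pi$ for $\gamma$-almost all $x$.

For such $x\in A$ put $\phi_j=2^j\xi_j(p(x))$ and $\lambda=\lambda(x)$. Then
\[
\theta_j=\phi_j+\lambda\sin\phi_j .
\]
The map $\phi\mapsto\phi+\lambda\sin\phi$ is a diffeomorphism of the circle. So $(\phi_j)$ has the limit distribution $\frac1{2\pi}(1+\lambda\cos\phi)\,d\phi$, under which $\cos\phi$ has mean $\lambda/2$. With
\[
\Lambda(p)=\limsup_{n\to\infty}\frac2n\sum_{j=1}^n\cos\big(2^j\xi_j(p)\big)
\]
we conclude that
\begin{equation}\label{eq:onepoint}
x=p(x)+\Lambda(p(x))\,\mathsf{n}(p(x))\qquad\text{for $\mu_0$-almost all }x .
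\end{equation}

\textsc{Step 3}: \emph{The coupling.} For $x\in A$ and $i=1,2$ let $S_i(x)=x+\frac i4\mathsf{n}(p(x))$, which lies in $\Omega$. Define
\[
\pi_0=\int\delta_x\otimes\tfrac12\big(\delta_{S_1(x)}+\delta_{S_2(x)}\big)\,d\mu_0(x),\qquad\mu_1=(e_1)_*\pi_0 .
\]
This coupling is concentrated on $\{|y-x|_H\le1\}$ and is not induced by a map. The function $u$ is bounded on $\Omega$, so every $\pi\in\Pi(\mu_0,\mu_1)$ satisfies
\[
\int|y-x|_H\,d\pi\ge\int u\,d\mu_1-\int u\,d\mu_0 .
\]
By Step 1 equality holds for $\pi_0$. Hence $\pi_0$ is optimal, and every optimal coupling is concentrated on pairs in $A\times\Omega$ with $u(y)=u(x)+|y-x|_H$. For such a pair $|y-p(x)|_H\le u(y)$, and uniqueness of the nearest point gives $p(x)=p(y)$. By \eqref{eq:onepoint}, every optimal coupling is therefore the image of $\mu_1$ under
\[
y\mapsto\big(p(y)+\Lambda(p(y))\,\mathsf{n}(p(y)),\,y\big).
\]
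Thus $\pi_0$ is the only optimal coupling.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:finite}}

The proof rests on the fact that the differential of the optimal map has non-negative real eigenvalues, even though it need not be symmetric. For costs of the form $c(y-x)$ this is well known, see \cite{Agu} and \cite[Section 6.2]{AGS}.

We use the following change of variables formula \cite[Lemma 5.5.3]{AGS}. Let $\mu$ be a probability measure on $\R^d$ with Lebesgue density $f$, and let $F:\R^d\to\R^d$ be injective and approximately differentiable on a Borel set of full $\mu$-measure. Then $F_*\mu$ is absolutely continuous if and only if $\det DF\ne0$ holds $\mu$-almost everywhere. In that case its density $\tilde f$ satisfies $\tilde f(F)\,|\det DF|=f$ $\mu$-almost everywhere.

\begin{proof}[Proof of Lemma \ref{lem:finite}]
Let $E$ be the affine hull of $\supp\m$ and $d=\dim E$. For $d=0$ there is nothing to show. The bilinear form $-D_{xy}k$ stays symmetric and positive definite when $k$ is restricted to $E\times E$. So we may assume $E=\R^d$. Then $\m$ has a Lebesgue density $w$. In the setting (K) it is given by \eqref{eq:borell}. In the setting (G) it is a multiple of $e^{-Q}$, and $Q$ is a positive definite quadratic form.

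Let $\pi$ be a minimizer. By Kantorovich duality there is a continuous function $\psi$ on $\supp\mu_1$ such that $\pi$ is concentrated on the pairs $(x,y)$ for which $y$ attains the minimum in
\[
\varphi(x)=\min_{y\in\supp\mu_1}\big(k(x,y)-\psi(y)\big),\qquad x\in\R^d .
\]
The function $\varphi$ is locally semiconcave, so the set $\Omega$ of its points of differentiability has full Lebesgue measure. For $x\in\Omega$ every minimizing $y$ satisfies
\begin{equation}\label{eq:first}
\nabla\varphi(x)=\nabla_xk(x,y).
\end{equation}
The map $y\mapsto-\nabla_xk(x,y)$ has positive definite differential and is therefore injective. Hence the minimizer $y=T(x)$ is unique, and $\pi=(\id\times T)_*\mu_0$. By compactness of $\supp\mu_1$ the map $T$ is continuous on $\Omega$. Exchanging the roles of the marginals shows that $T$ is invertible.

By Alexandrov's theorem, at almost every $x\in\Omega$ the function $\varphi$ has a second order expansion, and $\nabla\varphi|_\Omega$ is differentiable with symmetric differential $D^2\varphi(x)$. At such a point $k(\cdot,T(x))-\varphi$ is minimal, so $D_{xx}k(x,T(x))-D^2\varphi(x)$ is positive semi-definite. The implicit function theorem applied to \eqref{eq:first} shows that $T|_\Omega$ is differentiable at $x$ with
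\[
DT(x)=(-D_{xy}k)^{-1}\big(D_{xx}k-D^2\varphi(x)\big),
\]
where the derivatives of $k$ are taken at $(x,T(x))$. This is the product of a symmetric positive definite matrix and a symmetric positive semi-definite one. Its eigenvalues $\lambda_1,\dots,\lambda_d$ are thus real and non-negative. For $T_t=(1-t)\id+tT$ we get
\[
J_t(x):=\det DT_t(x)=\prod_{i=1}^d(1-t+t\lambda_i).
\]
In particular, $J_t>0$ for $t<1$, and $t\mapsto J_t^{1/d}$ is concave on $[0,1]$.

For $t\in(0,1)$ the map $T_t$ is injective on $\Omega$. Indeed, suppose $T_t(x)=T_t(x')$ with $x\ne x'$, and put $y=T(x)$, $y'=T(x')$. Then $y'-y=-\frac{1-t}t(x'-x)$, and therefore
\begin{multline*}
k(x,y)+k(x',y')-k(x,y')-k(x',y)\\
=\int_0^1\!\!\int_0^1\big\langle x'-x,\,D_{xy}k\big(e_s(x,x'),e_{s'}(y,y')\big)(y'-y)\big\rangle\,ds\,ds'>0 .
\end{multline*}
This contradicts the fact that $y$ and $y'$ attain the minima defining $\varphi(x)$ and $\varphi(x')$.

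Now apply the change of variables formula. Since $\mu_1$ is absolutely continuous, $J_1>0$ holds $\mu_0$-almost everywhere. Each $\mu_t=(T_t)_*\mu_0$ has a Lebesgue density and is concentrated on the convex set $\{w>0\}$. Hence $\mu_t=\rho_t\m$, and for every $t\in[0,1]$
\begin{equation}\label{eq:jacobian}
\rho_t(T_t(x))=\frac{\rho_0(x)\,w(x)}{w(T_t(x))\,J_t(x)}\qquad\text{for $\mu_0$-almost all }x .
\end{equation}

In the setting (K), the $r$-th power of the right-hand side of \eqref{eq:jacobian} is, up to a factor independent of $t$, equal to
\[
\frac{W(T_t(x))^{1+dr}}{\big(J_t(x)^{1/d}\big)^{dr}} .
\]
The function $(\alpha,\beta)\mapsto\alpha^{1+dr}\beta^{-dr}$ is convex on $(0,\infty)^2$, increasing in $\alpha$ and decreasing in $\beta$. Since $W(T_t(x))$ is convex in $t$ and $J_t(x)^{1/d}$ is concave in $t$, the quotient is convex in $t$. Therefore
\[
\rho_t(T_t)^r\le(1-t)\rho_0^r+t\rho_1(T)^r\qquad\mu_0\text{-almost everywhere}.
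\]

In the setting (G), the logarithm of the right-hand side of \eqref{eq:jacobian} equals $Q(T_t(x))-\log J_t(x)$ up to a term independent of $t$. The function $-\log J_t(x)$ is convex in $t$, and
\[
Q(T_t(x))=(1-t)Q(x)+tQ(T(x))-t(1-t)Q(T(x)-x).
\]
Therefore, $\mu_0$-almost everywhere,
\[
\log\rho_t(T_t)+t(1-t)Q(T-\id)\le(1-t)\log\rho_0+t\log\rho_1(T).
\]
In both settings integration against $\mu_0$ gives \eqref{eq:II}.
\end{proof}

\begin{thebibliography}{AKP04}

\bibitem[Agu05]{Agu} M.~Agueh, \emph{Existence of solutions to degenerate parabolic equations via the Monge--Kantorovich theory}, Adv. Differential Equations \textbf{10} (2005).

\bibitem[AGS08]{AGS} L.~Ambrosio, N.~Gigli, and G.~Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem[AKP04]{AKP} L.~Ambrosio, B.~Kirchheim, and A.~Pratelli, \emph{Existence of optimal transport maps for crystalline norms}, Duke Math. J. \textbf{125} (2004).

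\bibitem[BB16]{BB} M.~Bardelloni and S.~Bianchini, \emph{The decomposition of optimal transportation problems with convex cost}, Bull. Inst. Math. Acad. Sin. (N.S.) \textbf{11} (2016).

\bibitem[BD18]{BD} S.~Bianchini and S.~Daneri, \emph{On Sudakov's type decomposition of transference plans with norm costs}, Mem. Amer. Math. Soc. \textbf{251} (2018).

\bibitem[Bog98]{Bog} V.~I. Bogachev, \emph{Gaussian measures}, American Mathematical Society, 1998.

\bibitem[Bor74]{Bor1} C.~Borell, \emph{Convex measures on locally convex spaces}, Ark. Mat. \textbf{12} (1974).

\bibitem[Bor75]{Bor2} C.~Borell, \emph{Convex set functions in $d$-space}, Period. Math. Hungar. \textbf{6} (1975).

\bibitem[Car11]{Car} L.~Caravenna, \emph{A proof of Sudakov theorem with strictly convex norms}, Math. Z. \textbf{268} (2011).

\bibitem[Cav12]{Cav} F.~Cavalletti, \emph{The Monge problem in Wiener space}, Calc. Var. Partial Differential Equations \textbf{45} (2012).

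\bibitem[CDP11]{CDP} T.~Champion and L.~De~Pascale, \emph{The Monge problem in $\mathbb{R}^d$}, Duke Math. J. \textbf{157} (2011).

\bibitem[CFM02]{CFM} L.~A. Caffarelli, M.~Feldman, and R.~J. McCann, \emph{Constructing optimal maps for Monge's transport problem as a limit of strictly convex costs}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem[CH15]{CH} F.~Cavalletti and M.~Huesmann, \emph{Existence and uniqueness of optimal transport maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{32} (2015).

\bibitem[EG99]{EG} L.~C. Evans and W.~Gangbo, \emph{Differential equations methods for the Monge--Kantorovich mass transfer problem}, Mem. Amer. Math. Soc. \textbf{137} (1999).

\bibitem[F\"U04]{FU} D.~Feyel and A.~S. \"Ust\"unel, \emph{Monge--Kantorovitch measure transportation and Monge--Amp\`ere equation on Wiener space}, Probab. Theory Related Fields \textbf{128} (2004).

\bibitem[Gig12]{Gig} N.~Gigli, \emph{Optimal maps in non branching spaces with Ricci curvature bounded from below}, Geom. Funct. Anal. \textbf{22} (2012).

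\bibitem[Kel17]{Kell} M.~Kell, \emph{Transport maps, non-branching sets of geodesics and measure rigidity}, Adv. Math. \textbf{320} (2017), arXiv:1704.05422.

\bibitem[Mag22]{Mag} M.~Magnabosco, \emph{A metric stability result for the very strict CD condition}, J. Funct. Anal. \textbf{283} (2022).

\bibitem[McC97]{McC} R.~J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. \textbf{128} (1997).

\bibitem[Nol-a]{Nol1} V.~Nolot, \emph{Optimal transport on the classical Wiener space with different norms}, arXiv preprint.

\bibitem[Nol-b]{Nol2} V.~Nolot, \emph{Monge problem on infinite dimensional Hilbert space endowed with suitable Gaussian measure}, arXiv preprint.

\bibitem[Pre81]{Pre} D.~Preiss, \emph{Gaussian measures and the density theorem}, Comment. Math. Univ. Carolin. \textbf{22} (1981).

\bibitem[RS14]{RS} T.~Rajala and K.-T. Sturm, \emph{Non-branching geodesics and optimal maps in strong $CD(K,\infty)$-spaces}, Calc. Var. Partial Differential Equations \textbf{50} (2014).

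\bibitem[Sch18]{Sch} T.~Schultz, \emph{Existence of optimal transport maps in very strict $CD(K,\infty)$-spaces}, Calc. Var. Partial Differential Equations \textbf{57} (2018), arXiv:1712.03670.

\bibitem[Sud79]{Sud} V.~N. Sudakov, \emph{Geometric problems in the theory of infinite-dimensional probability distributions}, Proc. Steklov Inst. Math. \textbf{141} (1979).

\bibitem[Tal96]{Tal} M.~Talagrand, \emph{Transportation cost for Gaussian and other product measures}, Geom. Funct. Anal. \textbf{6} (1996).

\bibitem[TW01]{TW} N.~S. Trudinger and X.-J. Wang, \emph{On the Monge mass transfer problem}, Calc. Var. Partial Differential Equations \textbf{13} (2001).

\end{thebibliography}

\end{document}
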